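# Glauber dynamics on random regular graphs up to the algorithmic barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glauber dynamics for the hard-core model on a random $d$-regular graph was conjectured to mix rapidly up to the reconstruction threshold $\lambda_r=(\ln d)^{2+o(1)}$. This was known for $\lambda=O(d^{-1/2})$. We prove optimal mixing for $\lambda\le c/(\ln d\,\ln\ln d)^2$ and exponentially slow mixing for $1+\varepsilon\le\lambda\le(\ln d)^3$. So the conjecture is false as stated, but it is true up to polylogarithmic factors and asymptotically correct in terms of density. By the same method, Glauber dynamics for proper colourings mixes in $O(n^2)$ steps with only $(1+\varepsilon)d/\ln d$ colours.

## 1. Introduction

Throughout, $G$ is a uniformly random $d$-regular graph on a set $V$ of $n$ vertices. "Whp" means with probability tending to 1 as $n\to\infty$ with $d$ fixed. Glauber dynamics picks a uniform vertex and resamples its state conditionally on all the others. Mixing time is measured from the worst initial state.

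### Independent sets

The hard-core model gives each independent set $S$ probability proportional to $\lambda^{|S|}$. On worst-case graphs of degree $d$, efficient sampling stops at the uniqueness threshold $\lambda\sim e/d$. On $G$, rapid mixing has been conjectured up to the reconstruction threshold $\lambda_r=(\ln d)^{2+o(1)}$. See [C+, G+] for the conjecture and [BST] for the threshold.

The best previous result is due to Chen, Chen, Chen, Yin and Zhang [C+], who prove rapid mixing for $\lambda\le(1-\delta)/(2\sqrt{d-1}-1)$. Göbel, Jenssen, Michelen, Pappik, Perkins and Schiller [G+] gave a short proof of the same bound.

**Theorem 1.** There are absolute constants $c,d_0>0$ such that for $d\ge d_0$ the following holds whp. For every
$$0<\lambda\le \frac{c}{(\ln d\,\ln\ln d)^2}$$
and every induced subgraph $H$ of $G$, hard-core Glauber dynamics on $H$ has spectral gap at least $1/(3|V(H)|)$. On $G$ it mixes in $O_{d,\lambda}(n\log n)$ steps.

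**Theorem 2.** Let $0<\varepsilon\le1$, $d\ge d_0(\varepsilon)$ and $1+\varepsilon\le\lambda\le(\ln d)^3$. Whp, hard-core Glauber dynamics on $G$ has mixing time $e^{\Omega(n)}$.

As in [C+], one can measure $\lambda$ by the corresponding occupation density on the $d$-regular tree. The previous result reaches density $(\frac12+o(1))\ln d/d$. Theorems 1 and 2 place the transition at $(1+o(1))\ln d/d$. This is also the largest density at which efficient algorithms are known to find an independent set.

### Colourings with fewer colours than the degree

**Theorem 3.** Let $0<\varepsilon\le 1$, $d\ge d_0(\varepsilon)$ and $(1+\varepsilon)d/\ln d\le q\le2d$. Whp, for every induced subgraph $H$ of $G$, Glauber dynamics on the proper $q$-colourings of $H$ is irreducible and has spectral gap at least $1/(q|V(H)|)$. Hence it mixes on $G$ in $O(n^2q\ln q)$ steps, and there is an FPRAS for the number of $q$-colourings of $G$.

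The range $q>2d$ is classical [J]. Previous mixing results that apply to locally tree-like graphs need $q>d$:

- $q\ge d+3$ for large girth [CLMM];
- $q\ge(1+\delta)d$ for girth five [CL];
- $q\ge(1+o(1))d$ on $G(n,d/n)$, by Li and Yang [LY] and by Schiller (see [GZ]).

Rapid mixing at $q\sim d/\ln d$ was known on trees [SZ]. Galanis and Zhang [GZ] recently gave a different kind of sampler, based on edge insertion, for $G(n,d/n)$ with $q\ge d/\ln d$. It has expected running time $n^{8/5}$ and error $n^{-\omega(1)}$. They describe the transfer of Glauber mixing from trees to random graphs as a substantial remaining difficulty. Theorem 3 achieves this for random regular graphs, and allows any prescribed accuracy. The value $d/\ln d$ is the shattering threshold of $G(n,d/n)$ [AC], and no efficient algorithm is known to find a colouring with $(1-\varepsilon)d/\ln d$ colours.

We do not locate the hard-core threshold inside the window between Theorems 1 and 2. Theorem 2 also does not rule out fast convergence from a well-chosen initial state.

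### Method

The key idea comes from the matrix trickle-down method of Abdolazimi, Liu and Oveis Gharan [ALO]. Instead of bounding all links by one worst-case eigenvalue, one bounds each link by its own matrix, so that bad directions occurring in few links are averaged away. The argument of [C+] uses a single scalar bound. It stops at the worst link, the empty set, whose least eigenvalue is about $-2\sqrt d$.

We use diagonal matrix bounds that depend on the configuration and have large entries only at unstable local structures. We do the averaging through a Bochner identity [BCDP, G+] rather than through the recursion of [ALO]. Chen and Liu [CL] noted that matrix trickle-down can be recast in this way, and they exploited the terms coming from vertices at distance two. Here the sum-of-squares term of the identity pays for the large diagonal entries. For colourings this requires terms at all distances (Lemma 11).

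## 2. Preliminaries

Write $L=\ln d$. In the proofs $d$ is large, $n$ is large in terms of $d$, and $O(\cdot)$ and $o(\cdot)$ refer to $d\to\infty$. Implied constants depend at most on $\varepsilon$, except that $\mathrm{poly}(n)$ may depend on all fixed parameters.

Let $A$ be the adjacency matrix of $G$, and let $\bar A=A-\frac dn\mathbf 1\mathbf 1^{\top}$. Note that $A\succeq\bar A$. A subscript $W$ denotes restriction to $W\subseteq V$. An *$R$-fibre* is the set of valid configurations that agree with a given one outside $R$. We write $\mathrm{Var}_y g$ for the variance of $g$ when only $y$ is resampled.

Let $-\Delta$ generate an irreducible reversible chain. If $\|\Delta f\|^2\ge\gamma\langle f,\Delta f\rangle$ for all $f$, then its spectral gap is at least $\gamma$, as one sees by taking $f$ to be an eigenfunction.

**Lemma 4 (rare events).** Consider a finite product probability space whose factors have all atoms of mass at least $\pi\in(0,\frac12]$. If $s\geq0$ and $\Pr(F)\le e^{-2s}$, then every function $g$ satisfies
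$$s\,\mathbb E[g^2\mathbf 1_F]\le3\ln(1/\pi)\sum_y\mathbb E\,\mathrm{Var}_yg+e^{-s}\,\mathbb Eg^2 .$$

*Proof.* The log-Sobolev inequality for product measures [DS, Theorem A.1 and Lemma 3.2] gives
$$\mathrm{Ent}(g^2)\le\frac{\ln(1/\pi-1)}{1-2\pi}\sum_y\mathbb E\,\mathrm{Var}_yg,$$
and the constant is at most $3\ln(1/\pi)$. The entropy inequality gives $\mathbb E[g^2s\mathbf 1_F]\le\mathrm{Ent}(g^2)+\mathbb Eg^2\cdot\ln\mathbb Ee^{s\mathbf 1_F}$. Finally, $\ln\mathbb Ee^{s\mathbf 1_F}\le e^{-s}$. ∎

We use two further known facts.

**(BL)** [BL, Lemma 3.3]. Let $M$ be symmetric with zero diagonal and rows of $\ell_1$-norm at most $r$. Suppose $|\mathbf 1_S^\top M\mathbf 1_T|\le\beta\sqrt{|S||T|}$ for all disjoint $S,T$, where $\beta\le r$. Then $\|M\|=O(\beta(1+\ln(r/\beta)))$.

**(Bins)** [DR]. Throw balls independently, with arbitrary distributions, and let $X$ count the empty bins in a given set of bins. By negative association, $\Pr(X\le\mathbb EX/2)\le e^{-\mathbb EX/8}$.

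## 3. Properties of the random graph

Put $e(S,T)=\mathbf 1_S^\top A\mathbf 1_T$ and $\bar e(S,T)=d|S||T|/n$. For colourings, put $\eta=\varepsilon/20$ and $q_0=\lceil(1+\varepsilon/2)d/L\rceil$. Since $\varepsilon/(2+\varepsilon)>5\eta$,
$$q_0\,e^{-(1+o(1))d/q_0}\ge d^{5\eta}.\tag{1}$$

**Lemma 5.** Whp $G$ has the following properties.

- **(G1)** Each neighbourhood $N(v)$ spans at most one edge, and any two vertices have at most two common neighbours.
- **(G2)** For all $S,T\subseteq V$, with $t=\max(|S|,|T|)$,
$$|e(S,T)-\bar e(S,T)|\le100\big(\sqrt{\bar e(S,T)\,tL}+tL\big).$$
- **(G3)** For every map $\sigma:V\to[q_0]$, at most $nd^{-4\eta}$ vertices have a neighbourhood that misses fewer than $d^\eta$ colours.

The lower bound on $d$ needed for (G1) and (G2) is absolute.

*Proof.* We work in the configuration model, which is simple with probability bounded away from zero. Whp no subgraph on at most five vertices has more edges than vertices. This gives (G1).

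*A comparison with independent labels.* Fix $\sigma:V\to[r]$, with colour frequencies $\alpha_a$. Label each half-edge by the colour of the vertex it is matched to, and let $P$ be the law of this labelling. Let $Q$ be the law of independent labels with distribution $\alpha$. We claim that for every event $E$,
$$P(E)\le\mathrm{poly}(n)\sqrt{Q(E)}.\tag{2}$$

Let $m_{ab}$ count the half-edges at colour $a$ with label $b$, and let $m_a=dn\alpha_a$. Given $m=(m_{ab})$, both laws are uniform on the same $K_m=\prod_am_a!/\prod_{a,b}m_{ab}!$ labellings. If $P(m)>0$, then $m$ is symmetric and
$$P(m)=K_m\frac{\prod_{a<b}m_{ab}!\,\prod_a(m_{aa}-1)!!}{(dn-1)!!},\qquad Q(m)=K_m\prod_b\alpha_b^{m_b}.$$
Let $h$ denote Shannon entropy and put $J=2h(\alpha)-h(m/dn)$. By Stirling's formula, these probabilities are $e^{-dnJ/2}$ and $e^{-dnJ}$ up to polynomial factors. Hence $P(m)Q(E\mid m)\le\mathrm{poly}(n)\sqrt{Q(E)}$. Summing over the polynomially many $m$ proves (2).

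*Proof of (G2).* Colour the vertices by their membership in $S$ and $T$. Under $Q$, the count $e(S,T)$ is binomial with mean $\bar e(S,T)$. By Bernstein's inequality, (G2) fails with $Q$-probability at most $2e^{-75tL}$. For each $t\ge n/d^3$ there are at most $(en/t)^{2t}\le e^{8tL}$ pairs $(S,T)$, so (2) and a union bound suffice.

For smaller sets, the expected number of $s$-sets spanning at least $2s$ edges is at most
$$\binom ns\binom{ds}{2s}(2s/n)^{2s}\le(e^3d^2s/n)^s.$$
The sum over $1\le s\le2n/d^3$ tends to zero as $n\to\infty$. So whp $t<n/d^3$ implies $e(S,T)\le8t$. It also implies $\bar e(S,T)\le t$.

*Proof of (G3).* Under $Q$ the vertices receive their labels independently. The expected number of labels missed at a vertex is
$$\sum_a(1-\alpha_a)^d\ge q_0(1-1/q_0)^d\ge d^{5\eta},$$
by convexity and (1). By (Bins), a fixed $\sigma$ violates (G3) with $Q$-probability at most $2^n\exp(-nd^{-4\eta}d^{5\eta}/8)$. Apply (2) and sum over the $q_0^n$ maps. ∎

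Except in Section 5, we now fix a graph with these properties. Let $N^\circ(v)$ be $N(v)$ without the endpoints of the edge that it spans, if there is one. No vertex of $N^\circ(v)$ has a neighbour in $N(v)$. With $C_1=10100$, (G2) implies
$$|e(S,T)-\bar e(S,T)|\le\bar e(S,T)/4+C_1L\max(|S|,|T|).\tag{3}$$

**Lemma 6.**

(a) For $Z\subseteq V$, the edges meeting $Z$ form a $\kappa$-degenerate graph with $\kappa=O(d|Z|/n+L)$. They can therefore be oriented with out-degrees at most $\kappa$, and $\|A_Z\|\le2\sqrt{\kappa d}$.

(b) Let $D\ge3C_1L$. Call $U\subseteq V$ *large* if $|U|\ge2Dn/d$, and *small* otherwise. Call a vertex *exceptional* if $U$ is large and the vertex has fewer than $D$ neighbours in $U$, or if $U$ is small and it has more than $4D$. There are at most $4C_1Ln/d$ exceptional vertices.

(c) Suppose $D\ge L$, $|W|\le Dn/d$, and $G[W]$ has maximum degree at most $D$. Then $\|\bar A_W\|=O(\sqrt{DL}\,\ln(2D/L))$.

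*Proof.* (a) By (3), any set $T$ spans at most $e(Z\cap T,T)=O(d|Z|/n+L)|T|$ such edges. For the norm, sum $2|x_ux_w|\le\sqrt{d/\kappa}\,x_u^2+\sqrt{\kappa/d}\,x_w^2$ over the oriented edges $u\to w$.

(b) Let $S$ be the set of exceptional vertices, and assume $S\neq\emptyset$.

If $U$ is large, then $e(S,U)\le\bar e(S,U)/2$. So (3) gives $2D|S|\le\bar e(S,U)\le4C_1L\max(|S|,|U|)$. The maximum must be $|U|$, and hence $|S|\le4C_1Ln/d$.

If $U$ is small, (3) gives $4D|S|\le\frac52D|S|+C_1L\max(|S|,|U|)$. Again the maximum is $|U|$, and $|S|\le C_1L|U|/D\le2C_1Ln/d$.

(c) Take $S,T\subseteq W$ with $|S|\le|T|$. Both $e(S,T)$ and $\bar e(S,T)$ are at most $D|S|$. Their difference is therefore at most $200\sqrt{DL|S||T|}$: this is immediate if $D|S|\le L|T|$, and follows from (G2) otherwise. The rows of $\bar A_W$ have $\ell_1$-norm at most $2D$, and its diagonal has norm at most 1. Apply (BL) to the off-diagonal part with $\beta=200\sqrt{DL}$ and $r=200D$. ∎

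## 4. Proof of Theorem 1

Let $\mu$ be the hard-core measure on $H$. Let $U(S)$ be the set of vertices of $H$ outside $S$ with no neighbour in $S$. Let $-\Delta$ generate the chain that removes each $v\in S$ at rate 1 and adds each $v\in U(S)$ at rate $\lambda$. The Glauber transition matrix is $I-\Delta/((1+\lambda)|V(H)|)$. Since $\lambda\le\frac12$, it suffices to show that $\Delta$ has gap at least $\frac12$.

**The identity.** Given $f$, define $x=x(S)\in\mathbb R^V$ by $x_v=f(S+v)-f(S)$ for $v\in U(S)$, and $x_v=0$ otherwise. Then $\langle f,\Delta f\rangle=\lambda\,\mathbb E|x|^2$.

The *link* of $v$ is $\Omega_v=\{S:v\in U(S)\}$. For $g:\Omega_v\to\mathbb R$ put
$$\mathcal D_v(g)=\lambda\sum_y\ \sum_{S\not\ni y:\ S+y\in\Omega_v}\mu(S)\,\big(g(S+y)-g(S)\big)^2 .$$
The part indexed by $y$ is at least $\sum_{S\in\Omega_v}\mu(S)\mathrm{Var}_yg$. We claim that
$$\lambda^{-1}\|\Delta f\|^2=\mathbb E\big[(1+\lambda)|x|^2+\lambda\,x^\top Ax\big]+\sum_v\mathcal D_v(x_v).\tag{4}$$

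To see this, expand $\mathbb E(\Delta f)^2$ over ordered pairs of moves, at vertices $v$ and $y$.

- The pairs with $y=v$ contribute $(\lambda+\lambda^2)\mathbb E|x|^2$.
- Moves at adjacent vertices are both possible only when both vertices lie in $U(S)$. These pairs contribute $\lambda^2\,\mathbb E\,x^\top Ax$.
- For distinct nonadjacent $v,y$, group the states into squares $S,\ S+v,\ S+y,\ S+v+y$. Each square contributes $\lambda^2\mu(S)(x_v(S+y)-x_v(S))^2$.

This proves (4).

**The matrix bound.** Put $b=\ln(2/\lambda)$ and $D=8L/\lambda$. Let $t_w(S)=|N(w)\cap U(S)|$ if $w\in U(S)$ and this number is at least $D$. Otherwise let $t_w(S)=0$. We claim that every $x$ supported on $U(S)$ satisfies
$$-x^\top Ax\le\sum_v\Big(O\big(bL/\sqrt\lambda\big)+\frac1{24b}\sum_{w\in N(v)}t_w\Big)x_v^2.\tag{5}$$

For an edge $vw$ inside $U(S)$ with $t_w>0$, use
$$2|x_vx_w|\le\frac{t_w}{24b}x_v^2+\frac{24b}{t_w}x_w^2 .$$
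The second terms add up to at most $24b\,x_w^2$ at each $w$.

The remaining edges are those induced by $W=\{w\in U(S):t_w=0\}$, and $G[W]$ has maximum degree less than $D$. If $W$ were large in the sense of Lemma 6(b), all its vertices would be exceptional. That is impossible because $4C_1L<2D$. So Lemma 6(c) applies with $2D$, and gives
$$-x_W^\top Ax_W\le\|\bar A_W\|\,|x|^2=O(bL/\sqrt\lambda)\,|x|^2.$$
This proves (5).

**Paying for the large entries.** We claim that for every $g:\Omega_v\to\mathbb R$,
$$\frac{\lambda}{24b}\sum_{S\in\Omega_v}\mu(S)g(S)^2\sum_{w\in N(v)}t_w(S)\le\mathcal D_v(g)+\frac1d\sum_{S\in\Omega_v}\mu(S)g(S)^2.\tag{6}$$

Fix $w\in N(v)$ and let $R=(N^\circ(w)\cap V(H))\setminus\{v\}$. This set is independent and contains no neighbour of $v$. On an $R$-fibre of $\Omega_v$, let $R'$ consist of the vertices of $R$ with no occupied neighbour. These are occupied independently, each with probability $\lambda/(1+\lambda)\geq\lambda/2$.

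On this fibre, $t_w$ can be nonzero only at the state with $S\cap R=\emptyset$. Suppose its value there is $t\ge D$. Then $|R'|\ge t-3$, so that state has conditional probability at most $(1+\lambda)^{-(t-3)}\le e^{-\lambda t/2}$. Lemma 4 with $s=\lambda t/4\ge2L$ gives, on the fibre,
$$\tfrac\lambda4\,\mathbb E[t_wg^2]\le3b\sum_{y\in R}\mathbb E\,\mathrm{Var}_yg+d^{-2}\,\mathbb Eg^2 .$$
This is trivially true on fibres where $t_w$ vanishes. Sum over the fibres, with their $\mu$-weights, and over $w\in N(v)$. By (G1) each $y$ occurs for at most two $w$, so (6) follows.

**Conclusion.** Combining (4), (5) and (6),
$$\lambda^{-1}\|\Delta f\|^2\ge\Big(1-\frac1d-O\big(L\sqrt\lambda\,\ln(2/\lambda)\big)\Big)\mathbb E|x|^2 .$$
For $\lambda\le c/(L\ln L)^2$ the error term is $O(\sqrt c\,\ln(1/c))$. So for small $c$ the gap of $\Delta$ is at least $\frac12$.

For the mixing time, apply the Poincaré inequality to $f=\sum_va_v\mathbf 1_{v\in S}$. Since $\mu(v\in S)\le\frac13$,
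$$\mathrm{Var}f\le2\sum_va_v^2\,\mu(v\in S)\le3\sum_va_v^2\,\mathrm{Var}(\mathbf 1_{v\in S}).$$
Every pinning leaves a hard-core model on an induced subgraph. So under every pinning, the influence matrix has all eigenvalues at most 2. All nonzero conditional marginals are at least $\lambda(1+\lambda)^{-d-1}$, and every pinned chain is irreducible. By the theorem of Chen, Liu and Vigoda [CLV], these three properties imply $O(n\log n)$ mixing on graphs of bounded degree. ∎

## 5. Proof of Theorem 2

We show that the chain is trapped near an almost maximum independent set. Put $\gamma=\varepsilon/12$ and $\delta=\gamma^2/4$, so that $\lambda/(1+\lambda)\ge\frac12+2\gamma$. Let
$$k=\Big\lfloor\frac{2n}d\,(L-\ln L+1-\ln2-\delta)\Big\rfloor,\qquad j_0=\lceil(\tfrac12+\gamma)k\rceil .$$
Frieze and Łuczak [FŁ] proved that whp the independence number of $G$ is $\frac{2n}d(L-\ln L+1-\ln2+o(1))$. So whp $G$ has an independent $k$-set.

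In the configuration model, the expected number of independent $k$-sets is
$$\binom nk\prod_{i=0}^{dk-1}\Big(1-\frac{dk-1-i}{dn-1-2i}\Big)\le\exp\Big(k\ln\frac{en}k-\frac{k(dk-1)}{2n}\Big)\le e^{2\delta k}.$$

Let $X_j$ be the sum of $\lambda^{|S|}$ over all pairs $(I,S)$ of independent sets with $|I|=k$ and $|S\cap I|=j$. Given that $I$ is independent, its half-edges are matched to uniformly random distinct half-edges outside $I$. So a given $j$-subset of $I$ has no edge to a given set $J\subseteq V\setminus I$ with probability at most $e^{-dj|J|/n}$. For $j\ge j_0$ we have $dj/n\ge(1+\gamma)L$. Summing over $J$,
$$\mathbb EX_j\le e^{2\delta k}\binom kj\lambda^j\,(1+\lambda d^{-1-\gamma})^n\le e^{3\delta k}\binom kj\lambda^j .$$
Hoeffding's inequality gives $\binom k{j_0}\lambda^{j_0}\le e^{-7\delta k}(1+\lambda)^k$. By Markov's inequality, whp
$$X_{j_0}\le e^{-3\delta k}(1+\lambda)^k,\qquad\sum_{j\ge j_0}X_j\le e^{4\delta k}(1+\lambda)^k.\tag{7}$$

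Fix an independent $k$-set $I$, and let $\mathcal A=\{S:|S\cap I|\ge j_0\}$. The subsets of $I$ alone give $\mathcal A$ weight at least $\frac12(1+\lambda)^k$. The chain can leave $\mathcal A$ only from states with $|S\cap I|=j_0$. By (7), these carry at most a $2e^{-3\delta k}$ fraction of the weight of $\mathcal A$.

It remains to check that $\mu(\mathcal A)\le\frac12$. By (7), the weight of $\mathcal A$ is at most $\exp(O(nL\ln L/d))$. A triangle-free graph on $n'$ vertices with maximum degree at most $d$ has at least $\exp((\frac12-o(1))n'L^2/d)$ independent sets [DJPR]. Whp $G$ becomes triangle-free after deleting at most $\ln n$ vertices. Since $\lambda\geq1$, the total weight is at least $\exp(nL^2/(3d))$, so indeed $\mu(\mathcal A)\le\frac12$.

The conductance is therefore at most $2e^{-3\delta k}$, and the mixing time is at least $e^{3\delta k}/8$. ∎

## 6. Proof of Theorem 3

For a partial colouring $\omega$ and any $y\in V$, let the *list* $\Lambda_y(\omega)$ be the set of colours not used on $N(y)$. Put $\ell_y=|\Lambda_y|$ and
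$$B(\omega)=\{y\in V:\ell_y(\omega)<d^\eta\}.$$
Give colour $q_0$ to all uncoloured vertices and to all vertices with a colour above $q_0$. Then (G3) shows that
$$|B(\omega)|\le nd^{-4\eta}\quad\text{for every }\omega.\tag{8}$$

### 6.1 Irreducibility

**Lemma 7.** The set $\Omega$ of proper $q$-colourings of $H$ is nonempty and connected under single-vertex recolourings.

*Proof.* We adapt the greedy argument of Anastos and Frieze [AF]. Consider a set of vertices each of which sees all of some fixed $q_0$ colours. By (G3) and Lemma 6(a), it induces a $\kappa$-degenerate graph with $\kappa=O(d^{1-4\eta})\le q-q_0-2$. The colourings of a $\kappa$-degenerate graph from a palette of at least $\kappa+2$ colours are connected under recolourings [DFFV].

For $i=1,\dots,q_0$, let $T_i$ be a maximal independent set of $H-(T_1\cup\dots\cup T_{i-1})$. Colour $T_i$ with $i$. The remainder is $\kappa$-degenerate, so it can be coloured with colours above $q_0$. Call the resulting colouring $\tau$.

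Let $i\le q_0$, and suppose a colouring has class $j$ equal to $T_j$ for all $j<i$. For $j=i+1,\dots,q_0+1$ in turn, recolour with $j$, for as long as possible, vertices whose colour is $i$ or exceeds $j$. Afterwards, every vertex with colour in $\{i\}\cup\{q_0+2,\dots,q\}$ sees all the colours in $[q_0+1]\setminus\{i\}$. These vertices can therefore be recoloured, within their own palette of $q-q_0$ colours, so that $i$ is unused. Now recolour $T_i$ with $i$.

After doing this for $i=1,\dots,q_0$, recolour the remainder to agree with $\tau$. ∎

### 6.2 The identity

Let $\Delta$ be the graph Laplacian of the recolouring graph on $\Omega$, with counting measure. Let $U_c(\sigma)$ be the set of $v\in V(H)$ with $c\in\Lambda_v(\sigma)\setminus\{\sigma(v)\}$. Given $f$, define $x^{\sigma,c}\in\mathbb R^V$ by $x^{\sigma,c}_v=f(\sigma^{v\to c})-f(\sigma)$ on $U_c(\sigma)$, and zero elsewhere. Then
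$$\langle f,\Delta f\rangle=\frac12\sum_{\sigma,c}|x^{\sigma,c}|^2=\sum_{\sigma}\sum_{v\in V(H)}\ell_v\mathrm{Var}_vf.\tag{9}$$

For $v\in V$ and $\Gamma\subseteq[q]$ with $|\Gamma|\le2$, the *link* $\Omega_{v,\Gamma}$ is the set of proper colourings of $H-v$ that use no colour of $\Gamma$ on $N(v)$. For a function $g$ on a link, let $\mathcal D(g)$ be the sum of $(g(\omega)-g(\omega'))^2$ over unordered pairs differing at exactly one vertex. Equivalently,
$$\mathcal D(g)=\sum_{\omega,y}\ell'_y\,\mathrm{Var}_yg,$$
where $\ell'_y$ is the number of colours $y$ can take in the link. We have $\ell_y'\ge\max(1,\ell_y-2)$, and $\ell'_y=\ell_y$ if $y\notin N(v)$.

Write $(\omega,a)$ for the extension of $\omega$ that gives $v$ colour $a$. For $v\in V(H)$ and $a\ne c$, define $g_{v,a,c}(\omega)=f(\omega,c)-f(\omega,a)$ on $\Omega_{v,\{a,c\}}$. Then
$$\|\Delta f\|^2=\sum_{\sigma,c}\Big[\frac12\sum_v\ell_v\,(x_v^{\sigma,c})^2+(x^{\sigma,c})^\top Ax^{\sigma,c}\Big]+\frac12\sum_v\sum_{a\ne c}\mathcal D(g_{v,a,c}).\tag{10}$$

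As before, expand over ordered pairs of moves.

- Pairs at the same vertex $v$ give the first term, because each $\{v\}$-fibre is a clique of size $\ell_v$.
- Pairs that move adjacent vertices to the same colour give the second term.
- Any other pair spans a square $\{\omega,\omega'\}\times\{a,c\}$ of proper colourings, where $v$ is the vertex of the first move. Its four corners together contribute $(g_{v,a,c}(\omega)-g_{v,a,c}(\omega'))^2$. The factor $\frac12$ accounts for the order of $a$ and $c$.

### 6.3 The matrix bound

Fix $\sigma$ and $c$, and let $U=U_c(\sigma)$. Split $U$ into at most $2L$ classes $U^k=\{u\in U:2^k\le\ell_u<2^{k+1}\}$, and put $D_k=2^kL^2$. Let $t_{w,k}=|N(w)\cap U^k|$ if $w\in U$ and this number is at least $D_k$. Otherwise let $t_{w,k}=0$. Put $t_w=t_w(\sigma,c)=\sum_kt_{w,k}$.

**Lemma 8.** Every $x$ supported on $U$ satisfies
$$-x^\top Ax\le\sum_v\Big(O\big(\ell_v/L+L^8\big)+\frac1{400L}\sum_{w\in N(v)}t_w\Big)x_v^2 .$$

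*Proof.* Apply Lemma 6(b) to each $U^k$ with $D=D_k$. Let $Z$ be the union of the exceptional sets, so that $|Z|=O(nL^2/d)$. Let $W$ be the union of the small classes with $Z$ removed, and put $W^k=W\cap U^k$. We split the edges of $G[U]$ into three groups.

*Edges inside $W$.* Take small classes $i\le k$. The set $W^i\cup W^k$ has size at most $4D_kn/d$ and induces degrees at most $8D_k$. By Lemma 6(c), $\bar A$ has norm $O(2^{k/2}L^{5/2})$ on it. Hence
$$2|x_{W^i}^\top\bar Ax_{W^k}|\le2^kL^{-2}|x_{W^k}|^2+O(L^7)|x_{W^i}|^2 .$$
Summing over $i\le k$ and using $A\succeq\bar A$ gives $-x_W^\top Ax_W\le\sum_vO(\ell_v/L+L^8)x_v^2$.

*Other edges that can be written as $uw$ with $u\in U^k$ and $t_{w,k}>0$.* Use
$$2|x_ux_w|\le\frac{t_w}{400L}x_u^2+\frac{400L}{t_w}x_w^2 .$$
A given $w$ has at most $t_w$ such neighbours $u$, so its second terms add up to at most $400Lx_w^2$.

*The remaining edges.* Each of these meets $Z$. Otherwise one endpoint would lie in a large class $U^k$, and the other endpoint $w\notin Z$ would have $t_{w,k}>0$. By Lemma 6(a), orient these edges with out-degrees $O(L^2)$. For $u\to w$ use
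$$2|x_ux_w|\le\frac{\ell_u}{L^3}x_u^2+\frac{L^3}{\ell_u}x_w^2 .$$
The first terms add up to $O(\ell_u/L)x_u^2$ at $u$. In this group, $w$ has fewer than $D_k$ neighbours in each $U^k$. So the second terms add up to at most $L^3\sum_kD_k2^{-k}x_w^2\le2L^6x_w^2$. ∎

### 6.4 Paying for large degrees

**Lemma 9.** Let $v\in V(H)$ and $a\neq c$. Every $g$ on $\Omega_{v,\{a,c\}}$ satisfies
$$\sum_\omega g(\omega)^2\sum_{w\in N(v)}t_w\big((\omega,a),c\big)\le96L\,\mathcal D(g)+o(1)\sum_\omega g(\omega)^2 .$$

*Proof.* Fix $w\in N(v)$ and let $R=(N^\circ(w)\cap V(H))\setminus\{v\}$. On an $R$-fibre, the lists $\Lambda_y$ for $y\in R$ are constant. The colours on $R$ are independent and uniform in these lists. Put
$$R_k=\{y\in R:c\in\Lambda_y,\ 2^k\le\ell_y<2^{k+1}\},$$
and let $F_k$ be the event that no vertex of $R_k$ has colour $c$.

If $t_{w,k}>0$, then no neighbour of $w$ has colour $c$. So $F_k$ holds, $R_k=R\cap U^k$, and $t_{w,k}\le|R_k|+3$. Thus $t_{w,k}$ vanishes on the fibre unless $|R_k|\ge D_k/2$, and in that case $t_{w,k}\le2|R_k|\mathbf 1_{F_k}$.

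In the latter case, condition also on the colours of $R\setminus R_k$. Then $\Pr(F_k)\le e^{-2s}$ with $s=|R_k|2^{-k-2}\ge L^2/8$. Apply Lemma 4 with $\pi=1/q$, use $\ln q\le 2L$, and multiply by $2^{k+3}$:
$$\mathbb E[t_{w,k}\,g^2]\le48L\sum_{y\in R_k}\mathbb E[\ell_y\mathrm{Var}_yg]+8qe^{-L^2/8}\,\mathbb Eg^2 .$$
Sum over $k$, over the fibres and over $w$. The sets $R_k$ are disjoint, and each $y$ occurs for at most two $w$. ∎

### 6.5 Paying for short lists

The term $O(L^8)$ in Lemma 8 is harmless unless $v$ has a short list. A short list is unstable when most neighbours have long lists. The next lemma proves this by resampling a neighbourhood, as in Molloy [M].

Fix any link $\Omega_{v,\Gamma}$. Put $\theta=\varepsilon d/(4L)$ and
$$B_0(\omega)=\{z\in B(\omega):|N(z)\cap B(\omega)|\le\theta\},\qquad R_z=(N^\circ(z)\cap V(H))\setminus\{v\}.$$

**Lemma 10.** For every $z\in V$, on every $R_z$-fibre,
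$$d^{3\eta}\,\mathbb E[g^2\mathbf 1_{z\in B_0}]\le6L\sum_{y\in R_z}\mathbb E\,\mathrm{Var}_yg+\exp(-d^{3\eta})\,\mathbb Eg^2 .$$

*Proof.* The fibre is a product space, and $R_z\cap B$ is constant on it. We may assume $|R_z\cap B|\le\theta$, since otherwise the event $z\in B_0$ is empty.

Condition on the colours of $R_z\cap B$. At most $\theta+2$ neighbours of $z$ now have fixed colours, so we can choose $q_0$ colours that none of them uses. Each remaining $y\in R_z$ picks independently and uniformly from $\ell'_y\ge d^\eta-2$ colours. Suppose the chosen colour $a$ is missed with probability $e^{-m_a}$. Then
$$\sum_am_a\le\sum_{y\in R_z\setminus B}\ell_y'\ln\frac{\ell'_y}{\ell'_y-1}\le(1+o(1))d .$$
By Jensen's inequality and (1), the expected number of missed colours is at least $d^{5\eta}$. By (Bins), $\Pr(z\in B)\le\exp(-d^{5\eta}/8)$. Now apply Lemma 4 to the whole fibre with $s=d^{3\eta}$. ∎

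The neighbours of $v$ may have short lists too, and so may their neighbours, to unbounded depth. We handle this by following weighted walks inside $B$ from $v$ to $B_0$.

**Lemma 11.** Every $g$ on $\Omega_{v,\Gamma}$ satisfies
$$d^\eta\sum_\omega g(\omega)^2\,\mathbf 1_{v\in B(\omega)}\le\mathcal D(g)+o(1)\sum_\omega g(\omega)^2 .$$

*Proof.* Let $M=M(\omega)=\frac2\theta A_{B(\omega)}$, extended by zeros to $V\times V$. By (8) and Lemma 6(a), $\|A_B\|=O(d^{1-2\eta})$. Hence $\|M\|\le d^{-\eta}$ for every $\omega$. Define
$$\phi_z(\omega)=\mathbf 1_{v\in B}\sum_{j\ge0}M^j(v,z),\qquad\Phi(\omega)=\sum_z\phi_z(\omega)\ge\mathbf 1_{v\in B}.$$
Thus $\phi_z$ is the total weight of the walks from $v$ to $z$ inside $B$, with weight $2/\theta$ per step. Let $\psi_z(\omega)$ be the maximum of $\phi_z$ over the $R_z$-fibre of $\omega$. We prove three bounds, each valid for every $\omega$.

**(i)** $\sum_{z\in B_0}\phi_z\ge\Phi/2$.

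Indeed, $\phi\ge M\phi$ entrywise, and each column of $M$ indexed by $B\setminus B_0$ has sum at least 2. So $\Phi\ge2\sum_{z\in B\setminus B_0}\phi_z$.

**(ii)** $\sum_{z\in N(y)}\psi_z\le L^{O(1)}$ for every $y$.

Put $j_1=\lceil2/\eta\rceil$. Since $\sum_{j\ge j_1}\|M\|^j\le1/d$,
$$\phi_z\le\sum_{j<j_1}(2/\theta)^jA^j(v,z)+\frac1d .$$
The right side does not depend on $\omega$, so it also bounds $\psi_z$. Its sum over $z\in N(y)$ is at most $1+\sum_{j<j_1}(8L/\varepsilon)^j$.

**(iii)** $\sum_z\psi_z\le4d^3(1+\Phi)$.

Let $K_z$ be the ball of radius 2 around $z$, so $|K_z|\le 2d^2$. If $\omega'$ lies in the $R_z$-fibre of $\omega$, then $B(\omega')$ and $B(\omega)$ agree outside $K_z$. All entries of $\sum_jM(\omega')^j$ are at most 2, so always $\psi_z\le2$.

Suppose $v\notin K_z$. Split each walk counted by $\phi_z(\omega')$ at its first step $y\to u$ into $K_z$. The part up to $y$ lies in $B(\omega)$, that step has weight at most 1, and the continuations have total weight at most 2. In all cases, therefore,
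$$\psi_z(\omega)\le2\cdot\mathbf 1_{v\in K_z}+2\sum_{u\in K_z}\sum_{y\in N(u)}\phi_y(\omega).$$
Summing over $z$ proves (iii).

Now $\psi_z$ is constant on $R_z$-fibres and is at least $\phi_z$. Multiply Lemma 10 by $\psi_z$, and sum over the fibres, weighted by size, and over $z$. By (i), (ii) and (iii),
$$\frac{d^{3\eta}}2\sum_\omega g^2\Phi\le L^{O(1)}\mathcal D(g)+4d^3\exp(-d^{3\eta})\sum_\omega g^2(1+\Phi).$$
The part of the last term that contains $\Phi$ can be absorbed into the left side. The lemma follows because $\Phi\ge\mathbf 1_{v\in B}$ and $L^{O(1)}=o(d^{2\eta})$. ∎

### 6.6 Conclusion

In (10), split each $\frac12\mathcal D(g_{v,a,c})$ into two equal parts. Bound one from below by Lemma 9 and the other by Lemma 11, noting that $g_{v,a,c}(\omega)=x_v^{(\omega,a),c}$. Lemma 9 supplies the coefficient $\frac1{384L}\sum_{w\in N(v)}t_w$, which covers the corresponding term of Lemma 8. What remains is
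$$\|\Delta f\|^2\ge\sum_{\sigma,c,v}\Big(\frac{\ell_v}2+\frac{d^\eta}4\mathbf 1_{\ell_v<d^\eta}-O\big(\ell_v/L+L^8\big)\Big)(x_v^{\sigma,c})^2 .$$
For large $d$ every coefficient is at least 1. By Lemma 7, $\Delta$ has gap at least 1.

Since $\ell_v\le q$, (9) shows that Glauber dynamics has gap at least $1/(q|V(H)|)$. Its transition matrix is positive semidefinite and $|\Omega|\le q^n$. So it is within total variation distance $\xi$ of uniform after $O(qn(n\ln q+\ln(1/\xi)))$ steps.

For counting, let $Z_i$ be the number of colourings of $H_i=G[\{v_1,\dots,v_i\}]$. The ratio $Z_i/Z_{i-1}$ is the mean of $\ell_{v_i}\in[0,q]$ over colourings of $H_{i-1}$. Lemma 11 with $H=H_i$, $v=v_i$, $\Gamma=\emptyset$ and $g=1$ shows that this mean is at least 1. Each ratio can therefore be estimated to relative error $\xi/(2n)$ from polynomially many samples. Multiplying the estimates gives an FPRAS. ∎

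## References

- [AC] D. Achlioptas, A. Coja-Oghlan. Algorithmic barriers from phase transitions. FOCS 2008.
- [AF] M. Anastos, A. Frieze. On the connectivity threshold for colorings of random graphs and hypergraphs. arXiv:1803.05246.
- [ALO] D. Abdolazimi, K. Liu, S. Oveis Gharan. A matrix trickle-down theorem on simplicial complexes and applications to sampling colorings. FOCS 2021.
- [BCDP] A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. J. Funct. Anal. 232 (2006).
- [BL] Y. Bilu, N. Linial. Lifts, discrepancy and nearly optimal spectral gap. Combinatorica 26 (2006).
- [BST] N. Bhatnagar, A. Sly, P. Tetali. Decay of correlations for the hardcore model on the $d$-regular random graph. arXiv:1405.6160.
- [C+] X. Chen, Z. Chen, Z. Chen, Y. Yin, X. Zhang. Rapid mixing on random regular graphs beyond uniqueness. arXiv:2504.03406.
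- [CL] X. Chen, K. Liu. A spectral local-to-global principle for spin systems on graphs with girth at least five. arXiv:2608.25491.
- [CLMM] Z. Chen, K. Liu, N. Mani, A. Moitra. Strong spatial mixing for colorings on trees and its algorithmic applications. FOCS 2023.
- [CLV] Z. Chen, K. Liu, E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. STOC 2021.
- [DFFV] M. Dyer, A. Flaxman, A. Frieze, E. Vigoda. Randomly coloring sparse random graphs with fewer colors than the maximum degree. Random Structures Algorithms 29 (2006).
- [DJPR] E. Davies, M. Jenssen, W. Perkins, B. Roberts. On the average size of independent sets in triangle-free graphs. Proc. Amer. Math. Soc. 146 (2018).
- [DR] D. Dubhashi, D. Ranjan. Balls and bins: a study in negative dependence. Random Structures Algorithms 13 (1998).
- [DS] P. Diaconis, L. Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. Ann. Appl. Probab. 6 (1996).
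- [FŁ] A. Frieze, T. Łuczak. On the independence and chromatic numbers of random regular graphs. J. Combin. Theory Ser. B 54 (1992).
- [G+] A. Göbel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller. A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545.
- [GZ] A. Galanis, X. Zhang. Sampling colourings of $G(n,d/n)$ down to non-reconstruction. arXiv:2611.40185.
- [J] M. Jerrum. A very simple algorithm for estimating the number of $k$-colorings of a low-degree graph. Random Structures Algorithms 7 (1995).
- [LY] Z. Li, K. Yang. Rapid mixing for sampling colorings of random graphs up to tree uniqueness threshold. arXiv:2610.25391.
- [M] M. Molloy. The list chromatic number of graphs with small clique number. J. Combin. Theory Ser. B 134 (2019).
- [SZ] A. Sly, Y. Zhang. The Glauber dynamics of colorings on trees is rapidly mixing throughout the nonreconstruction regime. Ann. Appl. Probab. 27 (2017).
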